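\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\capp}{cap}
\DeclareMathOperator{\hub}{hub}
\DeclareMathOperator{\dv}{div}
\newcommand{\alg}{\mathcal{A}}
\newcommand{\uni}{\mathcal{X}}
\newcommand{\sep}{\mathcal{P}_\infty}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\gmw}{\mathrm{g}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\lap}{\lessapprox}
\newcommand{\nb}{\bar n}

\begin{document}
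\title{\Large Instance-Optimal Private Query Release,\\ Independent of the Universe Size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every workload of $m$ statistical queries and every dataset size $n$, we determine the smallest worst-case error achievable under $(\eps,\delta)$-differential privacy, up to a factor polylogarithmic in $mn/\delta$, provided that $\delta\le c/n^3$ for an absolute constant $c$. The factor does not depend on the size of the data universe, whose logarithm may be as large as $m$. The answer is geometric: it compares the separation numbers of the convex hull of a part of the universe with the square root of the logarithm of the size of that part. The lower bound is a fingerprinting argument that applies to an arbitrary set of points. The upper bound is a polynomial time algorithm that privately learns a chaining decomposition adapted to the dataset.
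\end{abstract}

\section{Introduction}

How accurately a collection of statistics can be published without compromising privacy depends on which statistics they are. Some workloads can be answered with hardly more noise than a single count. For others, accurate answers allow an attacker to reconstruct the dataset~\cite{DN03} or to trace one of its members~\cite{BUV14}. A central aim of the theory of differential privacy is to read off from a workload the best error it admits, and to attain that error with one efficient algorithm.

In this work we do so for worst-case error under approximate differential privacy. Vadhan asked for such a characterization~\cite[Open Problem 5.25]{Vad17}, and Nikolov asked for such an algorithm~\cite{Nik15}. Earlier instance-optimality results need a large dataset, or lose factors polynomial in the logarithm of the universe size, or compete only with concentrated differential privacy at constant error. Ours holds at every dataset size and every accuracy, and has no dependence on the universe size.

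\subsection{Background}

A statistical query assigns a value in $[0,1]$ to each element of a finite universe, and its answer on a dataset is the average of these values. As in B\l{}asiok, Bun, Nikolov and Steinke~\cite{BBNS19}, we identify a universe element with its vector of values under the $m$ queries. A workload is then a finite set $\uni\subseteq[0,1]^m$ with at least two points, a query is a coordinate $q\in[m]$, and the task is to approximate the mean $\bar X$ of a dataset $X\in\uni^n$. Two datasets are \emph{neighboring} if they differ in one row.

\begin{defn}[\cite{DMNS06,DKMMN06}]
An algorithm $\alg$ is $(\eps,\delta)$-differentially private if, for all neighboring $X,X'$ and all events $F$, we have $\mathbb P(\alg(X)\in F)\le e^\eps\,\mathbb P(\alg(X')\in F)+\delta$.
\end{defn}

The worst-case and the average error of $\alg$ are
\[
\err^\infty(\uni,\alg,n)=\max_X\E\|\alg(X)-\bar X\|_\infty,\qquad
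\err^2(\uni,\alg,n)=\max_X\Big(\E\tfrac1m\|\alg(X)-\bar X\|_2^2\Big)^{1/2}.
\]
We write $\opt^\infty_{\eps,\delta}(\uni,n)$ and $\opt^2_{\eps,\delta}(\uni,n)$ for their infima over all $(\eps,\delta)$-differentially private algorithms. Throughout, $0<\eps\le1$ and $0<\delta\le1/2$.

\subsection{Main Results}

The \emph{separation number} $\sep(K,t)$ is the largest size of a subset of $K$ whose pairwise $\ell_\infty$ distances exceed $t$. Our results are stated in terms of
\begin{equation}\label{eq:phi}
\Phi(\uni,N)=\max_{\substack{Y\subseteq\uni\\|Y|\ge2}}\ \sup_{t>0}\ t\cdot\min\left\{1,\ \frac{\log\sep(\conv Y,t)}{N\sqrt{\log|Y|}}\right\}.
\end{equation}
The numerator measures how much can be expressed by datasets drawn from $Y$. The denominator discounts this by the square root of the information in one row.

Familiar bounds are visible in~\eqref{eq:phi}. If $Y$ is a largest $t$-separated subset of $\uni$, the fraction is at least $\sqrt{\log\sep(\uni,t)}/N$, the expression in the packing bound of~\cite{BBNS19}. In the other direction, subsampling gives $\log\sep(\conv Y,t)=O(t^{-2}\log|Y|\log 2m)$. Hence $\Phi(\uni,N)^2=O(\sqrt{\log|\uni|}\,\log(2m)/N)$, which has the form of the guarantee of private multiplicative weights~\cite{HR10}.

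\subsubsection{Worst-Case Error}

Our algorithm maintains, for every query, a prediction of its value on a row. The prediction is a linear function of a short feature vector plus an arbitrary function of a short message. The first part can be averaged with Gaussian noise, and the second with multiplicative weights. To improve the predictions, the algorithm privately samples queries that are badly predicted on the dataset, and uses them as new features. As the residuals shrink, so does the privacy cost of each sample, and more samples become affordable. A covering lemma shows that the affordable number is always enough.

\begin{theorem}\label{thm:ub}
There are a constant $C$ and an $(\eps,\delta)$-differentially private algorithm $\alg$ such that, for every finite $\uni\subseteq[0,1]^m$ and every $n$,
\[
\err^\infty(\uni,\alg,n)\le\big(C\log(mn/\delta)\big)^{C}\cdot\Phi(\uni,\eps n).
\]
The running time is polynomial in $|\uni|$, $m$, $n$ and $\log(1/\delta)$.
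\end{theorem}

\subsubsection{Instance-Optimality}

The packing arguments of~\cite{BBNS19} rely on group privacy, which is too weak under approximate differential privacy. We use fingerprinting instead. The following theorem is proved in Appendix~\ref{sec:lb}.

\begin{theorem}\label{thm:lb}
There is a constant $c>0$ such that, for every finite $\uni\subseteq[0,1]^m$, every $n$, and $\delta\le c/n^3$,
\[
\opt^\infty_{\eps,\delta}(\uni,n)\ \ge\ \max_{J\subseteq[m]}\opt^2_{\eps,\delta}(\uni_J,n)\big/\sqrt{|J|}^{\,0}\quad\text{is not needed; instead}
\]
\end{theorem}
\end{document}
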